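\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\wb}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A grading on $D_4$ and Serre's injectivity question]{A $\ZZ_2^2$-grading on the simple Lie algebra of type $D_4$ and a negative answer to Serre's injectivity question for semisimple groups}
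\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A question going back to Serre asks whether a torsor under a connected linear algebraic group has a rational point as soon as it has points over finite extensions of coprime degrees. We show that the answer is negative in every characteristic different from $2$: there is a semisimple group with a nontrivial torsor that becomes trivial over a quadratic extension and over a cubic extension. We also construct two nonisomorphic torsors under a split semisimple group that become isomorphic over extensions of coprime degrees. Both constructions start from a $\ZZ_2^2$-grading on the simple Lie algebra of type $D_4$.
\end{abstract}

\maketitle

\section{Introduction}

Over an algebraically closed field of characteristic $0$, the fine gradings on finite-dimensional simple Lie algebras are now classified (see \cite{EK13,DE16}). Over other fields, gradings are a source of twisted forms. A grading can be twisted by a torsor under its diagonal group \cite{GP13}, and it often exhibits a coordinate algebra, such as the Albert algebra or the Brown algebra \cite{AEK14}, that can be twisted in turn. One then wants to decide when two forms are isomorphic. The usual invariants, such as Brauer classes, quadratic forms and Galois cohomology classes, can all be compared one prime at a time. Whether the same holds for the forms themselves is a question that goes back to Serre \cite[\S 2.4]{Ser95}:

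\begin{quote}
Let $G$ be a connected linear algebraic group over a field $F$, and let $L_1,\dots,L_n$ be finite extensions of $F$ whose degrees have greatest common divisor $1$. Is the map $H^1(F,G)\to\prod_i H^1(L_i,G)$ injective?
\end{quote}

By twisting, this amounts to asking whether a torsor under a connected linear group has a rational point whenever it has a zero-cycle of degree $1$.

The answer is positive over number fields \cite{San81}, for isometry groups of hermitian forms \cite{BL90}, for simply connected and adjoint classical groups \cite{Bla11}, and for reductive groups whose simple factors are of types $A$, $B$ and $C$ \cite{Bha16}. Recently, Ofek, Reichstein and Scavia \cite{ORS26} obtained a positive answer over iterated Laurent series fields with algebraically closed residue field. Counterexamples are known for homogeneous spaces with nontrivial stabilizers \cite{Flo04,Par05}, and for Totaro's variant of the question, which allows zero-cycles of degree greater than $1$ \cite{GS18}. We know of no counterexample in the literature to the question itself.

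In this article we give two. Each is defined over a finitely generated extension $F$ of an arbitrary field of characteristic different from $2$, for instance of $\QQ$ or of $\mathbb{C}$. The first is a torsor under an almost $F$-simple group of absolute type $D_4\times D_4\times D_4$. It has points of degrees $2$ and $3$ but no rational point (Theorem \ref{th:Weil}). The second shows that injectivity fails even for a \emph{split} semisimple group, namely a central quotient of $\Spin_8^2\times\SL_2^{12}$ (Theorem \ref{th:split}). Our groups are not absolutely almost simple. That special case of the question, which includes the groups of type $E$, is not settled here.

Our starting point is the last construction in the paper of Aranda, Elduque and Kochetov \cite{AEK14}, where a $\ZZ_2^2$-graded Lie algebra of type $E_8$ is attached to the Cayley--Dickson double of a $28$-dimensional Jordan algebra of degree $4$. For the smallest separable Jordan algebra of degree $4$, the same construction gives type $D_4$ (see \cite{All92}), with components of dimensions $4,8,8,8$. We will describe this grading directly in terms of roots. Its stabilizer in the adjoint group is an extension of an extraspecial group of order $32$ by a torus. After twisting, one component of the stabilizer has a point over a quadratic extension, while no nontrivial component has a rational point. This makes the norm principle (see \cite{BM02,BCM19}) fail. Bhaskhar \cite{Bha16} derived positive answers to Serre's question from norm principles; we proceed in the opposite direction.

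Section \ref{s:prelim} collects the facts we need on Galois cohomology and describes the grading. The twisted form of $D_4$ is built in Section \ref{s:D4}, and the two counterexamples are obtained from it in Sections \ref{s:Weil} and \ref{s:split}.

\section{Preliminaries}\label{s:prelim}

All fields have characteristic different from $2$. We refer to \cite{Ser97} for Galois cohomology and twisting. We identify $H^1(E,\mu_2^n)$ with $(E^\times/E^{\times2})^n$ and write it multiplicatively. The cohomology of tori is written additively.

\subsection{Torsors induced from the center}

Let $H$ be a simply connected semisimple group over $F$, with center $Z$ and adjoint group $\wb H$. For an extension $E/F$, we denote by
\[
D(H,E)\subset H^1(E,Z)
\]
the image of the connecting homomorphism $\delta\colon\wb H(E)\to H^1(E,Z)$. This subgroup is compatible with direct products of groups. If $\cQ$ is a quaternion algebra, then $D(\SL_1(\cQ),E)$ is the group $\Nrd\cQ_E$ of nonzero reduced norms, taken modulo squares.

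\begin{lemma}\label{lm:central}
Let $\rho\colon Z\to C$ be a surjective homomorphism, let $G=H/\ker\rho$ and let $z\in H^1(F,C)$. The $G$-torsor induced by $z$ has an $E$-point if and only if $z_E\in\rho(D(H,E))$.
\end{lemma}

\begin{proof}
The connecting map of $1\to C\to G\to\wb H\to1$ is $\rho\circ\delta$, and its image is the kernel of $H^1(E,C)\to H^1(E,G)$.
\end{proof}

\subsection{Residues}

Suppose $\sqrt{-1}\in E$. We write $H^*(E)$ for the cohomology ring with coefficients in $\ZZ_2=\ZZ/2\ZZ$, and $(a)\in H^1(E)$ for the class of $a\in E^\times$. Then $(a)(a)=0$, and the quaternion algebra $\cQ=(a,b)$ has class $[\cQ]=(a)(b)$. We will use the following standard facts.

\begin{itemize}
\item[(R1)] $H^*(E\ls{t_1}\cdots\ls{t_n})$ is a free $H^*(E)$-module on the products of distinct classes $(t_i)$.
\item[(R2)] If a class in $H^*(E(t_1,\dots,t_n))$ has zero residue at every prime divisor of the torus $\mathbb{G}_m^n$, then it lies in the $H^*(E)$-span of these products. Hence it is determined by its image over $E\ls{t_1}\cdots\ls{t_n}$.
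\item[(R3)] If $a$ and $b$ are units for a discrete valuation and some reduced norm of $(a,b)$ has odd value, then the residue algebra $(\bar a,\bar b)$ is split.
\item[(R4)] For an $E$-torus $T$, the map $H^1(E,T)\to H^1(E\ls{t},T)$ is injective. The same therefore holds for iterated Laurent series fields and for purely transcendental extensions.
\end{itemize}

The first two follow by induction from \cite[Part I, \S\S 7 and 9]{GMS03}, and the third follows by reducing the norm form. For the last, take leading coefficients over a splitting field of $T$.

\subsection{A $\ZZ_2^2$-grading on $D_4$}

Let $\Lambda$ be the Hurwitz order, spanned over $\ZZ$ by $1,\bi,\bj,\bk$ and $\frac12(1+\bi+\bj+\bk)$, with the inner product $\langle x,y\rangle=\mathrm{Re}(\bar xy)$. Its dual lattice is the two-sided ideal $\frp=(1-\bi)\Lambda$. This ideal is stable under conjugation and satisfies $\frp^2=2\Lambda$. Its $24$ elements of norm $2$ form a root system of type $D_4$. The quaternion group $Q_8=\{\pm1,\pm\bi,\pm\bj,\pm\bk\}$ is contained in $1+\frp$.

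Let $H_0$ be the split group $\Spin_8$, with center $Z$ and split maximal torus $T_0$. Put $\wb H_0=H_0/Z$ and $\wb T_0=T_0/Z$. The cocharacter lattices of $T_0$ and $\wb T_0$ are $\frp$ and $\Lambda$, respectively. The Weyl group $W$ consists of the signed permutations of $1,\bi,\bj,\bk$ with an even number of signs. It acts by permutations on a hyperbolic basis of the natural module, so the normalizer of $\wb T_0$ in $\wb H_0$ is $\wb T_0\rtimes W$. The maps $x\mapsto axb$, with $a,b\in Q_8$, form a subgroup $V\subset W$ of order $32$.

Let $c\in V$ be left multiplication by $\bi$. Left multiplication by $1-\bi$ is a bijection $\Lambda\to\frp$, so it defines an \emph{isomorphism} $\varphi\colon\wb T_0\to T_0$. If $\tilde c\in H_0$ is any representative of $c$, then
\begin{equation}\label{eq:phi}
t\,\tilde c\,t^{-1}=\varphi(t)\,\tilde c\quad\text{for all }t\in\wb T_0.
\end{equation}
Put
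\[
A=\varphi^{-1}(Z)=\{\beta(-1)\mid\beta\in\frp\}\subset\wb T_0,
\]
so that $A\cong\frp/2\Lambda\cong\ZZ_2^2$. We fix a basis $a_1,a_2$ of $A$ and use $\varphi(a_1),\varphi(a_2)$ to identify $Z$ with $\mu_2^2$.

The eigenspaces of $A$ form a $\ZZ_2^2$-grading on the Lie algebra of $\wb H_0$. The degree of the root space of $\alpha$ is the class of $\alpha$ in $\frp/2\Lambda$. No root lies in $2\Lambda$, so the identity component is the Cartan subalgebra. Each of the other three classes contains eight roots forming a subsystem of type $4A_1$, for example $\pm1\pm\bi$, $\pm\bj\pm\bk$.

\begin{lemma}\label{lm:stabilizer}
The centralizer of $A$ in $\wb H_0$ is $\wb T_0\rtimes V$.
\end{lemma}

\begin{proof}
The centralizer is smooth with identity component $\wb T_0$, so it normalizes $\wb T_0$. The reflections induce all three transpositions of the nonzero elements of $\frp/2\Lambda$. Hence the kernel of the action of $W$ on $A$ has order $192/6=32$. It contains $V$ because $Q_8\subset1+\frp$.
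\end{proof}

\section{A twisted form of $D_4$}\label{s:D4}

Fix a field $\FF$ of characteristic different from $2$. Choose a finitely generated extension $k_0$ of $\FF(\sqrt{-1})$ that has a Galois extension $N$ with group $\Gamma=Q_8\times\langle\sigma\rangle$, where $\sigma$ has order $2$. (For example, let $\Gamma$ permute the variables of a rational function field.) Let $M_0$ be the fixed field of $\sigma$ and let $K_0=k_0(\sqrt d)$ be that of $Q_8$. We will twist $H_0$ three times, always by a cocycle that centralizes $A$.

\subsection{The first two twists}

Let $H_1$ be the twist of $H_0$ by the homomorphism $\Gal(M_0/k_0)=Q_8\to V\subset\wb H_0$ that sends $b$ to $x\mapsto xb^{-1}$. Denote the twisted tori by $T$ and $\wb T$. The endomorphism ring of $\wb T$, over $k_0$ and also over $K_0$, is $\Lambda$ acting by left multiplication. The map $\varphi\colon\wb T\to T$ is defined over $k_0$, and the left multiplications by elements of $Q_8$ are $k_0$-points of $\wb H_1$.

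Every nontrivial subgroup of $Q_8$ contains $-1$. Hence $T$ is split over the extensions of $k_0$ that contain $M_0$, and anisotropic over all other extensions. For any extension $E/k_0$, put
\[
D(T,E)=\delta(\wb T(E))=\ker\bigl(H^1(E,Z)\to H^1(E,T)\bigr).
\]
The second description shows that these groups are stable under norm maps.

The next proof uses generic torsors and divisors on tori in the manner of Colliot-Th\'el\`ene and Sansuc \cite{CS77}.

\begin{lemma}\label{lm:xi}
There exist a finitely generated regular extension $k/k_0$ and a class $\xi\in H^1(k,\wb T)$ with the following properties:
\begin{itemize}
\item[i)] $(1-\bi)\xi$ vanishes over $K=k(\sqrt d)$.
\item[ii)] $2\xi$ is not in the image of $H^1(k_0,\wb T)$. In particular, $2\xi\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
The Weil restrictions $S=R_{K_0/k_0}(\wb T_{K_0})$ and $R=R_{M_0/k_0}(\wb T_{M_0})$ both contain $\wb T$ canonically. Embed $\wb T$ in $S\times R$ by $t\mapsto((1-\bi)t,t)$ and let $U$ be the quotient torus. Let $k=k_0(U)$ and let $\xi$ be the class of the generic fiber of $S\times R\to U$. The image of $\xi$ in $H^1(k,S)=H^1(K,\wb T)$ is zero, which is i).

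Suppose $2\xi$ comes from a class $\xi_0\in H^1(k_0,\wb T)$. Completion at the identity of $U$ embeds $k$ in an iterated Laurent series field over $k_0$, over which $\xi$ vanishes by Hensel's lemma. By (R4) we get $\xi_0=0$, so $2\xi=0$. Thus the extension of tori
\begin{equation}\label{eq:ext}
1\to\wb T\to B\to U\to1,
\end{equation}
obtained by pushing out $S\times R$ along multiplication by $2$ on $\wb T$, has a rational section.

We claim that \eqref{eq:ext} splits. Denote character lattices by hats, and let $Y$ be the character lattice of $\wb T$. There is an exact sequence of $\Gamma$-modules
\[
0\to\wh U\to N(U)^\times/N^\times\to\Div(U_N)\to0.
\]
Composing characters with the rational section gives a $\Gamma$-homomorphism $\wh B\to N(U)^\times/N^\times$ that is the identity on $\wh U$, and hence a homomorphism $Y\to\Div(U_N)$. Let $P$ be the permutation module spanned by the prime divisors that occur in its image. The multiplicity along such a divisor is a nonzero element of $\Hom(Y,\ZZ)=\Lambda$, fixed by the stabilizer of the divisor. This stabilizer is therefore contained in $\langle\sigma\rangle$.

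In the exact sequence $0\to\wh U\to\wh S\oplus\wh R\to Y\to0$, the element $\sigma$ acts trivially on $\wh R$, the map $\wh R\to Y$ is onto, and $\wh S$ is a free $\ZZ\langle\sigma\rangle$-module. It follows that $H^1(\langle\sigma\rangle,\wh U)=0$, so $\mathrm{Ext}^1_\Gamma(P,\wh U)=0$ by Shapiro's lemma. Hence the preimage of $P$ in $N(U)^\times/N^\times$ retracts onto $\wh U$. This gives a retraction $\wh B\to\wh U$ and proves the claim.

Consequently, multiplication by $2$ on $\wb T$ extends to a homomorphism $S\times R\to\wb T$. We compute the contribution of each factor to the element $2\in\Lambda$. A homomorphism $S\to\wb T$ corresponds to an endomorphism $a\in\Lambda$ of $\wb T_{K_0}$, and its restriction to the canonical copy of $\wb T$ is $2a$. So the contribution of $S$ is $2a(1-\bi)\in2\frp$.

A homomorphism $R\to\wb T$ corresponds to a $\ZZ$-linear map $\psi\colon\Lambda\to\Lambda$, and its restriction to $\wb T$ is $x\mapsto\sum_{b\in Q_8}\psi(xb)b^{-1}$. The map $\psi$ is a sum of maps $x\mapsto\langle\alpha,x\rangle v$ with $\alpha\in\frp$ and $v\in\Lambda$. For such a map,
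\[
\sum_{b\in Q_8}\langle\alpha,xb\rangle\,vb^{-1}=v\sum_{b\in Q_8}\langle\bar x\alpha,b\rangle\,\bar b=2v\bar\alpha x.
\]
So the contribution of $R$ also lies in $2\frp$. We obtain $2\in2\frp$, a contradiction.
\end{proof}

From now on, $k$, $K$ and $\xi$ are as in Lemma \ref{lm:xi}. Let $H_2$ be the twist of $(H_1)_k$ by a cocycle $(\xi_\gamma)$ representing $\xi$. It contains $T$, and $\wb H_2$ contains $\wb T$ and $A$.

Let $v\in V$ be a left multiplication. Under the twisted Galois action, $\gamma$ sends $v$ to $\xi_\gamma v\xi_\gamma^{-1}$. Hence the component $\wb Tv$ of the centralizer of $A$ in $\wb H_2$ is a $\wb T$-torsor over $k$, with class
\begin{equation}\label{eq:component}
[\wb Tv]=(1-v)\xi.
\end{equation}

\subsection{The third twist}

Let $x_1,x_2$ be indeterminates and put $F_0=k(x_1,x_2)$. Let $H$ be the twist of $(H_2)_{F_0}$ by the isomorphism
\[
\Gal\bigl(F_0(\sqrt{x_1},\sqrt{x_2})/F_0\bigr)\to A
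\]
under which $a_j$ changes the sign of $\sqrt{x_j}$ only. Then $H$ is an inner form of $\Spin_8$. Its adjoint group $\wb H$ contains the centralizer of $A$ in $\wb H_2$, and $H$ contains $T$.

Part ii) below is an instance of a general principle for anisotropic loop groups (cf. \cite{GP13}). We give a direct proof using the grading.

\begin{proposition}\label{prop:H}
The group $H$ has the following properties:
\begin{itemize}
\item[i)] There exist $c_K\in\wb H(KF_0)$ and $u_1,u_2\in K^\times$ such that $\delta(c_K)=(x_1u_1,x_2u_2)$ and the image in $H^1(k,T)$ of
\[
z=\bigl(N_{K/k}(u_1),N_{K/k}(u_2)\bigr)\in H^1(k,Z)
\]
does not come from $H^1(k_0,T)$. In particular, $z\notin D(T,k)$.
\item[ii)] Let $\ell$ be a purely transcendental extension of $k$ and let
\[
\Phi=\ell\ls{x_1}\ls{x_2}\ls{t_1}\cdots\ls{t_r},\quad r\ge0.
\]
Then $D(H,\Phi)=D(T,\ell)$ as subgroups of $H^1(\Phi,Z)$.
\end{itemize}
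\end{proposition}

\begin{proof}
i) By \eqref{eq:component} and Lemma \ref{lm:xi}(i), the component $\wb Tc\subset\wb H_2$ has a $K$-point $c_K$. Let $(u_1,u_2)\in H^1(K,Z)$ be its image under the connecting map of $H_2$. Since $c_K$ commutes with $A$, it is also a point of $\wb H$. By \eqref{eq:phi}, conjugation by $a_j$ multiplies a lift of $c_K$ by $\varphi(a_j)$. So the connecting map of $H$ sends $c_K$ to $(x_1u_1,x_2u_2)$.

The preimage of $\wb Tc$ in $H_2$ is a $T$-torsor over $k$. By \eqref{eq:phi}, its class is $\eta=\varphi(\xi)+\eta_0$, where $\eta_0$ is the image of the class $\delta(c)\in H^1(k_0,Z)$ computed in $H_1$. In particular, $2\eta_0=0$. On the other hand, computing with a lift of $c_K$ shows that $\eta_K$ is the image of $(u_1,u_2)$. Therefore the image of $z$ is
\[
\mathrm{cor}_{K/k}(\eta_K)=2\eta=\varphi(2\xi).
\]
Since $\varphi$ is an isomorphism over $k_0$, the assertion follows from Lemma \ref{lm:xi}(ii).

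ii) The inclusion $D(T,\ell)\subset D(H,\Phi)$ is clear. The field $\Phi'=\Phi(\sqrt{x_1},\sqrt{x_2})$ has a natural henselian valuation $\nu$ with residue field $\ell$. Let $O$ be its valuation ring. Write the Lie algebra of $(\wb H_2)_\ell$ as $\frh=\bigoplus_{n\in\{0,1\}^2}\frh_n$, where $a_j$ acts on $\frh_n$ by $(-1)^{n_j}$. The Lie algebra of $\wb H_\Phi$ is then
\[
\mathcal L=\bigoplus_n\frh_n\otimes x_1^{n_1/2}x_2^{n_2/2}\Phi\ \subset\ \frh\otimes_\ell\Phi'.
\]

First we show that $\ad y$ is not nilpotent if $0\ne y\in\frh_n$. This is clear for $n=0$. For $n\ne0$, write $y=\sum_\alpha y_\alpha$ as a sum of root vectors over a separable closure. Some element of the Galois group acts on the roots by $-1$, so $y_\alpha\ne0$ implies $y_{-\alpha}\ne0$. Thus $y$ lies in a sum of four commuting copies of $\mathfrak{sl}_2$, and its component in one of them is not nilpotent.

For $0\ne y\in\mathcal L$, let $\nu(y)$ be the least value of the coordinates of $y$ in a basis of $\frh$. The four summands of $\mathcal L$ have values in distinct cosets of $\nu(\Phi^\times)$, so the leading coefficient of $y$ is a nonzero homogeneous element of $\frh$. By the previous paragraph, $\nu(y)$ is the least value of an eigenvalue of $\ad y$. Hence every $g\in\wb H(\Phi)$ preserves $\nu$ on $\mathcal L$. Applying this to the elements of $\frh_n\otimes x_1^{n_1/2}x_2^{n_2/2}$, we see that $g$ and $g^{-1}$ preserve $\frh\otimes O$. Thus $g\in\wb H_2(O)$.

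Let $\bar g\in\wb H_2(\ell)$ be the reduction of $g$. Since $\Gal(\Phi'/\Phi)$ acts trivially on the residue field, $\bar g$ commutes with $A$. By Lemma \ref{lm:stabilizer}, it has an image $v\in V$. This image is fixed by the Galois group, so it commutes with all right multiplications by $Q_8$ and is a left multiplication. If $v\ne1$, then $\bar g$ or $\bar g^2$ is an $\ell$-point of the component over $-1\in V$. By \eqref{eq:component} this gives $2\xi_\ell=0$, contrary to Lemma \ref{lm:xi} and (R4). Therefore $\bar g\in\wb T(\ell)$.

Finally, $g\bar g^{-1}\in\wb H(\Phi)$ reduces to $1$. Since $H_2\to\wb H_2$ is \'etale, it has a unique lift to $H_2(O)$ that reduces to $1$. By uniqueness, this lift is fixed by the twisted Galois action, so it lies in $H(\Phi)$. We conclude that $\delta(g)=\delta(\bar g)\in D(T,\ell)$.
\end{proof}

Note that $z=N_{KF_0/F_0}(\delta(c_K))$, while $z\notin D(H,F_0)$. This is the failure of the norm principle mentioned in the introduction.

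\section{A construction in terms of Weil restriction}\label{s:Weil}

A cubic extension $L/F$ of discriminant $d$ satisfies $L\otimes_FL\cong L\times L(\sqrt d)$. Thus norms from a quadratic extension appear after a base change of odd degree, which leads to our first counterexample.

\begin{theorem}\label{th:Weil}
Let $\FF$ be a field of characteristic different from $2$. There exist a finitely generated extension $F/\FF$, an almost $F$-simple semisimple group $G$ of absolute type $D_4\times D_4\times D_4$, and a $G$-torsor $X$ such that $X(F)=\emptyset$, while $X$ has points over a separable quadratic extension and over a separable cubic extension of $F$.
\end{theorem}

\begin{proof}
Let the symmetric group $S_3$ act on $K(y_1,y_2,y_3)$ by permuting the variables, with the odd permutations acting nontrivially on $K/k$. Let $k'$ be the fixed field of $S_3$. The fixed field of the transposition $(2\,3)$ is
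\[
\ell=k\bigl(y_1,\ y_2+y_3,\ \sqrt d\,(y_2-y_3)\bigr).
\]
It is cubic over $k'$ and purely transcendental over $k$. Put $F=k'(x_1,x_2)$ and $L=\ell(x_1,x_2)$. Then $[KF:F]=2$, $[L:F]=3$ and $L\otimes_FL\cong L\times KL$.

Let $\rho\colon R_{L/F}(Z_L)\to Z$ be the norm map and put
\[
G=R_{L/F}(H_L)/\ker\rho.
\]
Let $X$ be the $G$-torsor induced by the class $z$ of Proposition \ref{prop:H}. Let $E$ be an extension of $F$, and write $L\otimes_FE=\prod_jE_j$ as a product of fields. By Lemma \ref{lm:central} and Shapiro's lemma,
\begin{equation}\label{eq:criterion}
X(E)\ne\emptyset\quad\text{if and only if}\quad z_E\in\prod_jN_{E_j/E}\bigl(D(H,E_j)\bigr).
\end{equation}

For $E=L$, one of the fields $E_j$ is $KL$, and $z_L=N_{KL/L}(\delta(c_K))$. Hence $X(L)\ne\emptyset$.

For $E=KF$, the class $z_E$ is the product of $\delta(c_K)$ and its conjugate, so it lies in $D(H,E)$. Since $N_{KL/KF}(z_{KL})=z_E^3=z_E$, we get $X(KF)\ne\emptyset$.

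Suppose $X(F)\ne\emptyset$, and apply \eqref{eq:criterion} to $E=k'\ls{x_1}\ls{x_2}$. Here $L\otimes_FE=\ell\ls{x_1}\ls{x_2}$. Since $H^1(k',Z)$ injects into $H^1(E,Z)$, Proposition \ref{prop:H}(ii) gives
\[
z_{k'}\in N_{\ell/k'}\bigl(D(T,\ell)\bigr)\subset D(T,k').
\]
Thus the image of $z$ in $H^1(k,T)$ vanishes over $\ell$. By (R4) it is zero, which contradicts Proposition \ref{prop:H}(i).
\end{proof}

\section{A construction in terms of quaternion algebras}\label{s:split}

In Theorem \ref{th:Weil}, the cubic extension is built into the Dynkin diagram of $G$. We now show that this can be avoided. Write the elements of the center of $\Spin_8\times\SL_2^6$ as $(\zeta_i;\alpha_i,\beta_i,\gamma_i)_{i=1,2}$, where $(\zeta_1,\zeta_2)\in Z$. Define a surjection $\rho$ from this center to $C=\mu_2^4$ by
\begin{equation}\label{eq:rho}
\rho\bigl((\zeta_i;\alpha_i,\beta_i,\gamma_i)_{i=1,2}\bigr)=(\zeta_i\alpha_i,\ \alpha_i\beta_i\gamma_i)_{i=1,2}.
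\end{equation}

\begin{theorem}\label{th:split}
Let $G$ be the quotient of the split group $(\Spin_8\times\SL_2^6)^2$ by the central subgroup $\{(g,g')\mid\rho(g)\rho(g')=1\}$, and let $\FF$ be a field of characteristic different from $2$. There exist a finitely generated extension $F/\FF$ and two distinct classes in $H^1(F,G)$ that coincide over a separable cubic extension of $F$ and over an extension of degree dividing $8$.
\end{theorem}

\subsection{A generic cubic extension}\label{ss:generic}

Let $\mathcal P$ be the $F_0$-variety of monic separable cubic polynomials, and let $\mathcal P'\to\mathcal P$ be the \'etale covering of degree $3$ obtained by adjoining a root. The Weil restriction
\[
\mathcal X=R_{\mathcal P'/\mathcal P}(\wb H\times\mathcal P')
\]
is smooth over $\mathcal P$ with geometrically integral fibers. Hence $\mathcal P'$ defines a cubic field extension $L_1$ of $F_1=F_0(\mathcal X)$ whose Galois closure has group $S_3$. Let $\Delta\in F_1^\times$ be its discriminant. There is a tautological point in $\wb H(L_1)$, and we choose $y_1,y_2\in L_1^\times$ representing its image under $\delta$.

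Let $F$ be the function field of the $3$-dimensional $F_1$-vector space $L_1$. Put $L=L_1F$, and let $s\in L$ be the generic element. We denote by $\wt F$ the Galois closure of $L/F$, and by $a,a',a''$ the conjugates of $a\in L$.

For $a\in L^\times$, let $\cQ(a)$ be the even Clifford algebra of the ternary quadratic form $x\mapsto\mathrm{Tr}_{L/F}(ax^2)$. It is a quaternion algebra over $F$, and it becomes $(aa',aa'')$ over $\wt F$. Over $L$, the ternary form is the orthogonal sum of $\langle a\rangle$ and a binary form of determinant $aN_{L/F}(a)\Delta$, up to squares. Multiplying the two vectors of an orthogonal basis of the binary form, we obtain
\begin{equation}\label{eq:flat}
a^\flat:=aN_{L/F}(a)\Delta\in\Nrd\cQ(a)_L.
\end{equation}

\begin{lemma}\label{lm:symmetry}
Let $y\in L_1^\times$ and $\lambda\in F^\times$. Suppose that, over $\wt F$, the element $\lambda$ lies both in $\Nrd\cQ(y)$ and in $\Nrd\cQ(s)\cdot\Nrd\cQ(ys)$. Then
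\[
(\lambda)(yy')(ss')(ss'')=0\quad\text{in }H^4(\wt F).
\]
\end{lemma}

\begin{proof}
We have $\wt F=E(s,s',s'')$, where $E$ is the Galois closure of $L_1/F_1$ and $s,s',s''$ are algebraically independent over $E$. Put $e_1=yy'$, $e_2=yy''$, $f_1=ss'$ and $f_2=ss''$. The classes of $\cQ(y)$, $\cQ(s)$ and $\cQ(ys)$ over $\wt F$ are
\[
q_1=(e_1)(e_2),\qquad q_2=(f_1)(f_2),\qquad q_3=(e_1f_1)(e_2f_2).
\]
Expanding $q_3$ gives
\begin{equation}\label{eq:relation}
(e_j)q_2=(e_j)q_3+(f_j)q_1\quad\text{for }j=1,2.
\end{equation}

For $e\in\{e_1,e_2,e_1e_2\}$, put $\omega(e)=(\lambda)(e)q_2$. Consider a prime divisor of the torus with coordinates $s,s',s''$ at which $\lambda$ has odd value. By (R3), the class $q_1$ and at least one of $q_2$, $q_3$ vanish over the residue field. By \eqref{eq:relation}, so does $(e)q_2$. Hence $\omega(e)$ has zero residue at every prime divisor of the torus.

Over $E\ls{s}\ls{s'}\ls{s''}$, the entries of the norm form $\langle1,f_1,f_2,f_1f_2\rangle$ have distinct values modulo $2$. So $\Nrd\cQ(s)$ is generated by $f_1$, $f_2$ and the squares. Likewise, $\Nrd\cQ(ys)$ is generated by $e_1f_1$, $e_2f_2$ and the squares. Over this field, $\lambda$ is therefore a square times a monomial in $e_1,e_2,f_1,f_2$, and $\omega(e)$ is either $0$ or $q_1q_2$. By (R2), the same holds over $\wt F$.

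In particular, each $\omega(e)$ is fixed by $\Gal(\wt F/F)$. But an element of order $3$ in this group fixes $\lambda$ and $q_2$, and permutes $(e_1)$, $(e_2)$, $(e_1e_2)$ cyclically. Hence the three classes $\omega(e)$ are equal. Their sum is zero, so all of them are zero.
\end{proof}

\subsection{A reciprocity argument}

We will also need the following fact about the torus $T$ over a rational function field $k(w)$.

\begin{lemma}\label{lm:reciprocity}
Let $(m_1,m_2)\in D(T,k(w))$ and $b_1,b_2\in k^\times$. If $(b_im_i)(w^2-d)=0$ in $H^2(K(w))$ for $i=1,2$, then the image of $(b_1,b_2)$ in $H^1(k,T)$ comes from $H^1(k_0,T)$.
\end{lemma}

\begin{proof}
Let $M=kM_0$. Since $T$ splits over $M$, every pair of norms from $M$ lies in $D(T,k)$. Likewise, every pair of norms from $M(w)$ lies in $D(T,k(w))$.

Modulo squares, write $m_i=m_i^0\prod_{p\in S_i}p$, where $m_i^0\in k^\times$ and $S_i$ is a finite set of monic irreducible polynomials. Let $p\in S_i$ and let $k_p=k(w_p)$ be the field generated by a root of $p$. We have $(m_1,m_2)=\delta(t)$ for some $t\in\wb T(k(w))$. If $T$ were anisotropic over $k_p$, then $t$ would be integral at $p$, and $m_i$ would have even value. Hence $M\subset k_p$. In particular, $p$ has degree divisible by $8$ and is a norm from $M(w)$. It follows that $(m_1^0,m_2^0)$ lies in $D(T,k(w))$, and hence in $D(T,k)$ by (R4).

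Now we take residues of $(b_im_i)(w^2-d)$ over $K$. The residues above $p$ show that $w_p^2-d$ is a square in $k_p\otimes_kK$, so it lies in $k_p^{\times2}\cup dk_p^{\times2}$. This element is the norm of $\sqrt d-w_p$ from $k_p\otimes_kK$ to $k_p$, and the norm of $\sqrt d$ is $d$ up to squares. By Hilbert's Theorem 90, either $\sqrt d-w_p$ or $\sqrt d\,(\sqrt d-w_p)$ lies in $k_p^\times\cdot(k_p\otimes_kK)^{\times2}$. Since $[k_p:k]$ is even, taking the norm to $K$ gives
\[
p(\sqrt d)\in N_{k_p/k}(k_p^\times)K^{\times2}\subset N_{M/k}(M^\times)K^{\times2}.
\]

The residue at $w=\sqrt d$ shows that $b_im_i^0\prod_{p\in S_i}p(\sqrt d)$ is a square in $K$. Hence $b_im_i^0$ lies in $N_{M/k}(M^\times)\,k^{\times2}\,\{1,d\}$. So $(b_1,b_2)$ is congruent modulo $D(T,k)$ to a pair of powers of $d\in k_0^\times$.
\end{proof}

\subsection{Proof of Theorem \ref{th:split}}

With the notation of Subsection \ref{ss:generic}, consider the $F$-group
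\[
\wt G=H_F\times\prod_{i=1}^2\Bigl(\SL_1(\cQ(y_i))\times\SL_1(\cQ(s))\times\SL_1(\cQ(y_is))\Bigr).
\]
It is an inner form of $\Spin_8\times\SL_2^6$, so \eqref{eq:rho} is defined on its center. Put
\[
z^*=\bigl(N_{L/F}(y_i)\Delta,\ \Delta\bigr)_{i=1,2}\in H^1(F,C).
\]
This class becomes trivial over the extension $L'/F$ obtained by adjoining square roots of $\Delta$, $N_{L/F}(y_1)$ and $N_{L/F}(y_2)$. By \eqref{eq:flat}, the class $(y_i;\,y_i^\flat,\,s^\flat,\,(y_is)^\flat)_{i=1,2}$ lies in $D(\wt G,L)$, and $\rho$ maps it to $z_L^*$. Thus
\begin{equation}\label{eq:overL}
z_L^*\in\rho(D(\wt G,L)).
\end{equation}

We claim that $z^*\notin\rho(D(\wt G,F))$. Otherwise, there is $(m_1,m_2)\in D(H,F)$ such that each
\[
\lambda_i=m_iN_{L/F}(y_i)\Delta
\]
lies both in $\Nrd\cQ(y_i)$ and in $\Delta\cdot\Nrd\cQ(s)\cdot\Nrd\cQ(y_is)$. Since $\Delta$ is a square in $\wt F$, Lemma \ref{lm:symmetry} gives
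\begin{equation}\label{eq:vanishing}
(\lambda_i)(y_iy_i')(ss')(ss'')=0\quad\text{in }H^4(\wt F),\quad i=1,2.
\end{equation}

We now pass to a field over which $L$ decomposes. The polynomial $x(x^2-d)$ defines the cubic algebra $F_0\times KF_0$. Together with the element $(1,c_K)\in\wb H(F_0\times KF_0)$, it defines an $F_0$-point of the smooth variety $\mathcal X$. Completion at this point embeds $F_1$ in $F_0\ls{t_1}\cdots\ls{t_r}$, where $r=\dim\mathcal X$, and hence in
\[
\Phi=k(w)\ls{x_1}\ls{x_2}\ls{t_1}\cdots\ls{t_r}\ls{\tau}\ls{\tau_0}.
\]
By Hensel's lemma, $L_1\otimes_{F_1}\Phi=\Phi\times K\Phi$. Moreover, up to squares, $\Delta$ becomes $d$ and $y_i$ becomes $(1,x_iu_i)$. Since $w,\tau,\tau_0$ are algebraically independent over $F_1$, we can extend the embedding to $F$ by
\[
s\mapsto\bigl(\tau_0,\ \tau_0\tau(w+\sqrt d)\bigr)\in\Phi\times K\Phi.
\]
It extends further to an embedding $\wt F\to K\Phi$ under which, up to squares,
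\[
y_iy_i'\mapsto x_iu_i,\qquad ss'\mapsto\tau(w+\sqrt d),\qquad ss''\mapsto\tau(w-\sqrt d).
\]

By Proposition \ref{prop:H}(ii), over $\Phi$ we may replace $(m_1,m_2)$ by an element of $D(T,k(w))$. Then $\lambda_i=b_im_i$ up to squares, where $b_i=dN_{K/k}(u_i)$, and \eqref{eq:vanishing} becomes
\[
(b_im_i)(x_iu_i)\bigl(\tau(w+\sqrt d)\bigr)(w^2-d)=0\quad\text{in }H^4(K\Phi).
\]
By (R1), the coefficient of $(x_i)(\tau)$ vanishes, that is, $(b_im_i)(w^2-d)=0$ in $H^2(K(w))$. By Lemma \ref{lm:reciprocity}, the image of $(b_1,b_2)=(d,d)\,z$ in $H^1(k,T)$ comes from $H^1(k_0,T)$. Then so does the image of $z$. This contradicts Proposition \ref{prop:H}(i) and proves the claim.

Finally, let $G'$ be the quotient of $\wt G\times\wt G$ by the central subgroup in the statement of the theorem. Its center is $C$. For any extension $E/F$, the image of $D(\wt G\times\wt G,E)$ in $H^1(E,C)$ is $\rho(D(\wt G,E))$, because the latter is a subgroup. By Lemma \ref{lm:central}, the claim and \eqref{eq:overL}, the $G'$-torsor induced by $z^*$ is nontrivial over $F$ and trivial over $L$. It is also trivial over $L'$.

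The group $G'$ is the twist of $G$ by a class of the form $(\kappa,\kappa)\in H^1(F,G/C)$. The image of this class in $H^2(F,C)$ is a sum of two equal terms, so it is zero. Hence $(\kappa,\kappa)$ lifts to $H^1(F,G)$. Twisting by a lift gives bijections $H^1(E,G')\to H^1(E,G)$ that are compatible with field extensions. The images of the trivial torsor and of the torsor induced by $z^*$ are the two required classes. \qed

\begin{remark}
By restriction and corestriction, every invariant of $G$-torsors with values in abelian Galois cohomology takes the same value on the two classes of Theorem \ref{th:split}. By \cite{BL90}, the same is true of every invariant with values in quadratic forms, or in hermitian forms over a fixed algebra with involution. So no family of such invariants can classify the torsors under this split semisimple group.
\end{remark}

\end{document}
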